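\documentclass[12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.95in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}

\begin{document}
\begin{frontmatter}
\title{Residual diffusivity in smooth steady random flows with a nonzero mean}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the effective diffusivity of a passive tracer in a steady incompressible random flow as molecular diffusion vanishes. The velocity fluctuation may be any nonzero isotropic Gaussian field with a smooth, compactly supported covariance in dimension $d\ge3$. We first prove that any nonzero mean velocity, however small, keeps the effective diffusivity uniformly positive definite in this limit. For mean velocities above a fixed threshold, we then prove that the transverse effective diffusivity has a finite positive limit. This limit is the diffusivity of the streamlines themselves, and the unbounded streamlines satisfy an invariance principle. In the same regime the longitudinal diffusivity diverges when $d=3$. In two dimensions the transverse diffusivity tends to zero. The proofs use a renewal structure created by the frozen velocity field, with constants independent of the molecular diffusion.
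\end{abstract}
\end{frontmatter}

\section{Introduction}
\noindent
Taylor \cite{Taylor} proposed that a disordered flow spreads particles diffusively by advection alone. The rate of spreading should then be essentially independent of molecular diffusion. This principle underlies eddy diffusivity models of turbulence \cite{MK}, mechanical dispersion in porous media \cite{Saffman}, and the random walk of magnetic field lines \cite{JP}. In the last two examples the vector field is steady and has a nonzero mean.

We consider the passive tracer model
\begin{equation}\label{sde}
dX_t=b(X_t)\,dt+\sigma\,dW_t,\qquad X_0=0,\qquad b=Ue_1+v,
\end{equation}
where $U>0$, $\sigma\ge0$, $v$ is a smooth, stationary, centered, divergence-free Gaussian field on $\R^d$, and $W$ is an independent Brownian motion. We write $X_t=(Z_t,Y_t)\in\R\times\R^{d-1}$. The effective diffusivity and its transverse block are
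\begin{equation}\label{DE}
D^E(\sigma)=\lim_{t\to\infty}\frac{\operatorname{Cov}(X_t)}{2t},\qquad
D^\perp(\sigma)=\lim_{t\to\infty}\frac{\E\,Y_t\otimes Y_t}{2t}.
\end{equation}
General homogenization theory only places $D^E(\sigma)$ between multiples of $\sigma^2$ and $\sigma^{-2}$. One speaks of \emph{residual diffusivity} when it does not vanish as $\sigma\to0$.

For flows that decorrelate in time, diffusion at $\sigma=0$ was proved in \cite{CX,KP97,FK99}, and a finite nonzero limit as $\sigma\to0$ was obtained for Ornstein--Uhlenbeck flows in \cite{FK02}. Lyu, Wang, Xin and Zhang \cite{LWXZ} proved convergence of structure-preserving schemes for $D^E$ under a temporal spectral gap. They observed residual diffusivity numerically and pointed to its existence as a difficult question. In all these works the flow keeps supplying new randomness. Without such a supply, residual diffusivity is known for special chaotic systems such as expanding Bernoulli maps \cite{CIN}.

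Much less is known for smooth steady random flows. Kesten and Papanicolaou \cite{KP79} proved a diffusion limit in which the ratio of the fluctuation to the mean tends to zero as time grows; see also \cite{K96,KR}. Those results do not describe the long-time behavior in a fixed flow. Komorowski and Krupa \cite{KK} treated fixed steady fields with a dominant mean and $\sigma>0$, and remarked that they knew of no result for $\sigma=0$. Topological arguments and simulations indicate that purely advective transverse dispersion is possible in three dimensions but not in two \cite{Lester16,Lester24}.

In this paper, we prove residual diffusivity for \eqref{sde}. Let $d\ge3$, and let $v$ be any nonzero isotropic field as above with compactly supported covariance. Our main results are the following.
\begin{enumerate}
\item For \emph{every} $U>0$ there is $c>0$ such that $\operatorname{Cov}(X_t)\ge 2ct\,I$ for all $t\ge2$ and all small $\sigma\ge0$. In particular,
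\[
D^E(\sigma)\ge cI\quad\text{for all small }\sigma>0
\]
(Theorem \ref{thm:lower}).
\item For $U\ge U_0$, with $U_0$ depending only on the law of $v$,
\[
\lim_{\sigma\to0}D^\perp(\sigma)=D^\perp(0),
\]
and this matrix is finite and positive definite. So the limits $t\to\infty$ and $\sigma\to0$ commute, and the unbounded streamlines obey an invariance principle (Theorem \ref{thm:limit}).
\end{enumerate}
The first statement is false for $d=2$ (Remark \ref{rem:2d}). The second is false for the longitudinal entry when $d=3$ (Proposition \ref{prop:long}). We do not treat $U=0$, and for $0<U<U_0$ we prove only the lower bound. We know of no earlier proof of either statement.

The argument uses regeneration levels in the sense of Sznitman and Zerner \cite{SZ}. In environments with finite-range dependence, the past is usually separated from the future by letting the particle's own noise carry it across a slab \cite{CZ,Shen,KK}. The probability of this event vanishes with $\sigma$. We let the Gaussian field inside the slab steer the tracer instead, and then apply Nummelin's splitting \cite{Num}. The steering is possible because of the Titchmarsh--Lions theorem on supports, and it needs $d\ge3$. The second difficulty is that for small $U$ the flow points backwards almost half of the time, so no perturbative ballisticity condition is available. We replace such a condition by the exact identity $\E Z_t=Ut$, which follows from incompressibility.

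Section 2 describes the flows and recalls two consequences of incompressibility. Section 3 constructs the slab crossings. Section 4 proves the lower bound, and Section 5 proves convergence as $\sigma\to0$. Section 6 lists the remaining questions.

\section{Preliminaries}
\noindent
We call $x_1$ the height of $x$. Constants $c,C,C_p$ may depend on $U$ and on the law of $v$, but never on $\sigma\in[0,1]$.

\subsection{The random flows}
\noindent
For a matrix field $G$ we put $(\dv G)_i=\sum_j\partial_jG_{ij}$. This vector field is divergence-free when $G$ is antisymmetric. The following assumption is in force throughout.

\begin{assumption}\label{ass}
We have $d\ge3$, $U>0$ and
\begin{equation}\label{field}
v=\dv\Psi,\qquad \Psi=\sum_{m=1}^{N}\varphi_m*\Xi_m .
\end{equation}
Here $N\ge1$, the functions $\varphi_m\in C_c^\infty(\R^d)$ are nonzero, and the $\Xi_m$ are antisymmetric matrices whose entries above the diagonal are independent white noises.
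\end{assumption}

For $d=3$ and $N=1$, $v$ is the curl of a mollified white noise. No symmetry of $\varphi_m$ is required.

\begin{lemma}
Every nonzero, centered, stationary, divergence-free Gaussian field with $O(d)$-invariant law and $C_c^\infty$ covariance has the law of a field \eqref{field}.
\end{lemma}
\begin{proof}
The spectral density of \eqref{field} is $\sum_m|\hat\varphi_m(k)|^2(|k|^2I-k\otimes k)$. That of the given field is $e(|k|)(I-k\otimes k/|k|^2)$, and continuity at the origin forces $e(0)=0$. Hence $s(t)=e(t)/t^2$ is an even entire function of exponential type, nonnegative and rapidly decreasing on $\R$. By \cite[Theorem 7.5.1]{Boas}, $s=|F|^2$ on $\R$ for an entire function $F$ of exponential type.

Take the real and imaginary parts of the even and odd parts of $F$. Since $s$ is even, it is the sum of the squares of these four functions. With each even one $f$ associate $f(|k|)$. With each odd one associate the $d$ functions $ik_jf(|k|)/|k|$. By the Paley--Wiener theorem, these are Fourier transforms of real $C_c^\infty$ functions. Take the nonzero ones as the $\varphi_m$.
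\end{proof}

Translating $\varphi_m$ does not change the law of $v$. After a change of the unit of length, we may therefore assume that $\varphi_m$ is supported in $\{|x|\le1/2\}$ and that the smallest horizontal slab containing its support is $\{|x_1|\le r_m\}$.

The \emph{lower noise at level $h$} consists of the restrictions of the $\Xi_m$ to $\{x_1<h+r_m\}$. The \emph{upper noise at level $g$} consists of their restrictions to $\{x_1>g-r_m\}$. Let $v_h^-$ and $v_g^+$ be the fields they generate through \eqref{field}, in versions whose $x$-derivatives are jointly continuous in $x$ and the level. For $g\ge h+1$ we have a decomposition into independent fields,
\[
v=v_h^-+v^0_{h,g}+v_g^+ .
\]
Only the first term is nonzero on $\{x_1\le h\}$, and only the last on $\{x_1\ge g\}$.

We use two facts about Gaussian measures \cite{Bog}. A centered Gaussian measure on a separable Banach space charges every ball centered at a point of the closure of its Cameron--Martin space. By Anderson's inequality, if $v$ is the sum of independent centered Gaussian fields, then every seminorm of a summand is stochastically dominated by that of $v$.

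We now fix some constants. Let
\[
\Lambda=[-1,7]\times[-6,6]^{d-1},\qquad K=[-10,10]^d,\qquad c_0=\frac{U^2}{8\,\E\, b_1(0)^2}.
\]
Choose any $M\ge1$ with
\begin{equation}\label{M}
\PP\big(\|v\|_{C^3(2K)}>M\big)\le c_0/4 .
\end{equation}
The same bound then holds for all $v_h^-$ and $v_g^+$. The $C^3$ norm is taken to dominate the supremum and the Lipschitz constant. Put
\[
M'=U+2M,\qquad \delta_0=\min\Big(\frac1{10},\frac U{16M'}\Big),\qquad t_0=\frac{\delta_0}{2M'},\qquad \eta=\frac{Ut_0}{50}.
\]
These choices give the following property.
\begin{itemize}
\item[(P)] Suppose a field $a$ is bounded by $M'$ and $M'$-Lipschitz on the ball $B(x,\delta_0)$. A path started at $x$ and driven by $\pm a$, plus a displacement of size at most $\eta$, stays in this ball for time $t_0$. In this ball $a_1\ge a_1(x)-U/16$.
\end{itemize}

\subsection{Lagrangian stationarity and effective diffusivity}
\noindent
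Almost surely $b$ is smooth and grows sublinearly. So \eqref{sde} has a unique global solution for each continuous path $W$. Let $\omega=(\Xi_m)$, and let $\theta_x$ denote spatial translation. The next lemma is classical \cite{PS}.

\begin{lemma}\label{lem:stat}
For each $t$, $\theta_{X_t}\omega$ has the law of $\omega$ and is independent of $W$. Consequently $X$ has stationary increments and $\E X_t=Ute_1$. Moreover, the pair $\big((X_t-X_{t-s})_{s\le t},\,b(X_t-\cdot)\big)$ has the law of $\big((X_s)_{s\le t},\,b\big)$.
\end{lemma}
\begin{proof}
Fix $W$. The flow map $\Phi(x)=x+X_t(\theta_x\omega)$ preserves volume. For $F\ge0$ and a probability density $\chi$, stationarity gives
\[
\E F(\theta_{X_t}\omega)=\E\!\int\!\chi(x)F(\theta_{\Phi(x)}\omega)\,dx
=\E\!\int\!\chi(\Phi^{-1}(y))F(\theta_y\omega)\,dy
=\E\!\int\!\chi(y+\Phi^{-1}(0))F(\omega)\,dy .
\]
The last expression is $\E F$. The reversed path solves \eqref{sde} with the field $b(X_t-\cdot)$ and the independent Brownian motion $\hat W_s=W_t-W_{t-s}$. Finally, $b(-\cdot)$ has the law of $b$, because the spectral density is even.
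\end{proof}

The following estimate uses the forward--backward decomposition of Lyons and Zheng \cite{LZ}.

\begin{lemma}\label{lem:mart}
For $0<\sigma\le1$ and $p\ge2$, we have $\big\|\sup_{s\le t}|X_s-Use_1|\big\|_{L^p}\le C_p\sqrt t/\sigma$.
\end{lemma}
\begin{proof}
By It\^o's formula, $\sigma\int_0^sv_i(X_u)\,du=\sum_j[\Psi_{ij}(X),W^j]_s$. This covariation is the limit of the difference between right-endpoint and left-endpoint Riemann sums. Hence
\[
\sigma\int_0^sv(X_u)\,du=\int_{t-s}^t\Psi(X_{t-u})\,d\hat W_u-\int_0^s\Psi(X_u)\,dW_u .
\]
By Lemma \ref{lem:stat}, the first term on the right is an It\^o integral for the filtration generated by $\theta_{X_t}\omega$ and $\hat W$. At each time both integrands have the law of $\Psi(0)$. The Burkholder--Davis--Gundy inequality completes the proof.
\end{proof}

In the frame moving with the mean, the tracer sees the centered time-dependent flow $v(x+Ute_1)$. Its evolution is a translation, so the spectral gap assumed in \cite{LWXZ} is absent. It does have a stationary stream matrix with all moments. For $\sigma>0$, the invariance principle of \cite{FK99b} for such flows and Lemma \ref{lem:mart} show that the limits \eqref{DE} exist. The proofs below do not rely on this fact.

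\section{Slab crossings and related properties}

\subsection{Steering the tracer by the velocity field}
\noindent
Fix $\ell\in[4,6]$, and write $\varphi=\varphi_1$ and $r=r_1$. A \emph{control} is a field $\varphi*\dv F$, where $F$ is smooth, antisymmetric and compactly supported in $\{r<x_1<\ell-r\}$. Controls are Cameron--Martin directions of $v^0_{0,\ell}$. We show that they are dense along any tube that makes a sideways detour.

\begin{lemma}\label{lem:dense}
Let $\mathcal T$ be a compact set such that
\begin{equation}\label{tube}
x_2\le2\ \text{ on }\mathcal T\cap\{x_1\notin(1,\ell-1)\},\qquad
x_2>3\ \text{ on }\mathcal T\cap\{|x_1-2|\le3/5\}.
\end{equation}
Let $G$ be antisymmetric, of class $C^1$, and compactly supported in $\{0<x_1<\ell\}$. Then $\dv G$ is a uniform limit of controls on $\mathcal T$.
\end{lemma}
\begin{proof}
Let $\mu$ be an $\R^d$-valued measure on $\mathcal T$ that annihilates all controls. By the Hahn--Banach theorem, it suffices to show that $\mu$ annihilates $\dv G$. For this it is enough that each distribution $\nu=\partial_j\mu_i-\partial_i\mu_j$ vanishes in $\{0<x_1<\ell\}$. With $\check\varphi(x)=\varphi(-x)$, we know that $\check\varphi*\nu=0$ in $\{r<x_1<\ell-r\}$.

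We use the Titchmarsh--Lions theorem \cite[Theorem 4.3.3]{Hor}. It states that, for compactly supported distributions, the convex hull of the support of a convolution is the sum of the convex hulls of the two supports.

By the first condition in \eqref{tube}, $\check\varphi*\nu$ is supported in $\{x_2\le5/2\}$. So $\nu$ is supported in $\{x_2\le3\}$. By the second condition, $\nu=\nu_-+\nu_+$, with supports in $\{x_1<7/5\}$ and $\{x_1>13/5\}$. The functions $\check\varphi*\nu_\pm$ have disjoint supports, so each vanishes in $\{r<x_1<\ell-r\}$. Thus $\check\varphi*\nu_-$ is supported in $\{x_1\le r\}$ and $\check\varphi*\nu_+$ in $\{x_1\ge\ell-r\}$. The support of $\check\varphi$ reaches both heights $\pm r$. A second application of the theorem places $\nu_-$ in $\{x_1\le0\}$ and $\nu_+$ in $\{x_1\ge\ell\}$.
\end{proof}

Let $\mathcal D_\ell=[\ell+\eta,\ell+2\eta]\times[-1,1]^{d-1}$. The next lemma is a Doeblin condition that needs no molecular diffusion.

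\begin{lemma}\label{lem:cross}
There are $c_1,\varepsilon>0$ with the following property. Let $\ell\in[4,6]$, and let $a$ be a deterministic field with $\|a\|_{C^3(\Lambda)}\le M'$ and $a_1(0)\ge U/8$. Let $\beta$ be a continuous path with $\beta(0)=0$ and $|\beta|\le\varepsilon$. Let $y$ solve
\[
y(t)=\int_0^t(a+v^0_{0,\ell})(y(s))\,ds+\beta(t)
\]
until it leaves $\Lambda$. Then, for every Borel set $A\subset\{x\in\mathcal D_\ell:a_1(x)\ge U/8\}$,
\[
\PP\big(y([0,1])\subset\Lambda,\ y(1)\in A\big)\ge c_1|A| .
\]
\end{lemma}
\begin{proof}
Consider the triples $(a,\ell,x)$ with $a,\ell$ as in the statement, $x\in\mathcal D_\ell$ and $a_1(x)\ge U/8$. They form a relatively compact subset of $C^2(\Lambda)\times\R\times\R^d$. Fix a triple in its closure. It suffices to prove the bound, with some positive constants, for all admissible pairs $(\tilde a,\tilde\ell)$ near $(a,\ell)$ and all $A$ in a neighborhood of $x$. A finite cover and a partition of $A$ then give the lemma.

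\emph{Step 1: a reference trajectory.} Let $\gamma$ be the integral curve of $a$ with $\gamma(0)=0$ on $[0,t_0]$, and the integral curve with $\gamma(1)=x$ on $[1-t_0,1]$. By (P), $\dot\gamma_1\ge U/16$ on both arcs. Since $Ut_0/16>2\eta$, both $\gamma(t_0)$ and $\gamma(1-t_0)$ lie in $\{0<x_1<\ell\}$. Complete $\gamma$ to a $C^3$ curve on $[0,1]$ with $\dot\gamma_1>0$, in such a way that a closed neighborhood $\mathcal T\subset\Lambda$ of it satisfies \eqref{tube}.

Write the curve as a graph over $x_1$. Let $q=(q_2,\dots,q_d)$ be the transverse displacement of a point from this graph. Let $w$ be any $\R^d$-valued $C^2$ function of $x_1$ with compact support in $(0,\ell)$. With a cutoff $\chi$ equal to $1$ near the origin, put
\[
G=\chi(q)\Big[q_2\,(w\otimes e_2-e_2\otimes w)+q_3\,(w\cdot\nabla q_2)(e_2\otimes e_3-e_3\otimes e_2)\Big].
\]
This is where $d\ge3$ is used. The matrix $G$ is of class $C^2$, and on the curve
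\[
\dv G=w-(w\cdot\nabla q_2)e_2+(w\cdot\nabla q_2)e_2=w .
\]
The choice $w=\dot\gamma-a(\gamma)$ gives a field $f_0=\dv G$ such that $\gamma$ is an integral curve of $a+f_0$.

\emph{Step 2: moving the endpoint.} A perturbation equal to $w$ along $\gamma$ moves the endpoint, to first order, by $\int_0^1J(t)w(\gamma_1(t))\,dt$. Here $J(t)$ is the linearized flow from time $t$ to time $1$, which is invertible. This linear map is therefore onto $\R^d$. So Step 1 provides fields $f_1,\dots,f_d$ such that the trajectory of $a+f_0+\sum_{i\ge1}\alpha_if_i$ ends at $x+\alpha+o(|\alpha|)$. Choose $\varrho>0$ so small that, for $|\alpha|\le\varrho$, this trajectory stays in the interior of $\mathcal T$ and ends within $\varrho/4$ of $x+\alpha$.

By Gronwall's inequality there is $\varepsilon>0$ with the following property. If we change the field by at most $\varepsilon$ on $\mathcal T$ and add a displacement $|\beta|\le\varepsilon$, the trajectory stays in $\mathcal T$ and ends within $\varrho/2$ of $x+\alpha$. Only the Lipschitz constant of the unchanged field enters here.

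\emph{Step 3: Gaussian coordinates.} By Lemma \ref{lem:dense}, we can approximate $f_0,\dots,f_d$ on $\mathcal T$, as closely as we wish, by controls $\varphi*\dv F_i$. We may take $F_0,\dots,F_d$ linearly independent. These fields are also controls for all $\tilde\ell$ near $\ell$. Projecting $\Xi_1$ onto the span of the $F_i$ gives
\[
v^0_{0,\tilde\ell}=\sum_{i=0}^d\alpha_i\,\varphi*\dv F_i+v' ,
\]
where $(\alpha_0,\alpha)$ is a nondegenerate Gaussian vector independent of $v'$, and its law does not depend on $\tilde\ell$.

Suppose that $|\alpha_0-1|$, $\|v'\|_{C^1(\Lambda)}$ and $\|\tilde a-a\|_{C^2(\Lambda)}$ are less than a sufficiently small $\varepsilon'$. By Step 2, the map $\alpha\mapsto y(1)$ is within $\varrho/2$ of $x+\alpha$ on $\{|\alpha|\le\varrho\}$. By Brouwer's theorem its image contains $B(x,\varrho/2)$. The map is Lipschitz with a deterministic constant $C$. So the preimage of $A\subset B(x,\varrho/2)$ has measure at least $C^{-d}|A|$.

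The density of $(\alpha_0,\alpha)$ is bounded below on the region considered. By Anderson's inequality, $\PP(\|v'\|_{C^1(\Lambda)}<\varepsilon')\ge\PP(\|v\|_{C^1(\Lambda)}<\varepsilon')>0$. Integrating over $\alpha$, $\alpha_0$ and $v'$ proves the bound.
\end{proof}

\subsection{Restarting the tracer}
\noindent
Let $\zeta_j$ be uniform on $[-1,1]$ and $u_j$ uniform on $[0,1]$, all independent of each other and of $(\omega,W)$. Define levels by
\[
g_j=h_j+5+\zeta_j,\qquad h_{j+1}=g_j+20 .
\]
Give $h_1\in(0,26)$ the stationary delay distribution, independently of everything else. Then the levels $h_j$ have intensity $1/25$ on $(0,\infty)$.

Let $T_j$ be the first time at which $Z=h_j$, and let $x^j=X_{T_j}$. We say that there is an \emph{attempt} at $j$ on the event
\[
A_j=\big\{T_j<\infty,\ b_1(x^j)\ge U/8,\ \|v^-_{h_j}\|_{C^3(x^j+K)}\le M\big\}.
\]
Let $\mathcal G_j$ be generated by $X_0$, the levels $h_1,\dots,h_j$, the lower noise at $h_j$, the variables $u_i$ with $i<j$, and $W$ stopped at $T_j$. It determines $T_j$, the path up to $T_j$, and $A_j$.

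Call a point $x$ above a level $g$ \emph{admissible} if $b_1(x)\ge U/8$ and $\|v_g^+\|_{C^3(x+K)}\le M$. This depends only on the upper noise at $g$. Suppose that
\begin{equation}\label{quiet}
A_j\text{ occurs}\quad\text{and}\quad\sigma|W_{T_j+t}-W_{T_j}|\le\varepsilon\ \text{ for }t\le1 .
\end{equation}
Condition on everything except $u_j$ and the noise that generates $v^0_{h_j,g_j}$. Let $\pi$ be the conditional law of $X_{T_j+1}$, restricted to the event that the tracer stays in $x^j+\Lambda$ during $[T_j,T_j+1]$.

If $x^j+\mathcal D_{5+\zeta_j}$ contains a point $x$ admissible for $g_j$, then $x^j+\Lambda\subset x+K$. So Lemma \ref{lem:cross} applies to $a=(Ue_1+v^-_{h_j}+v^+_{g_j})(x^j+\cdot)$. Hence $\pi$ dominates $c_1$ times Lebesgue measure on the admissible points of $x^j+\mathcal D_{5+\zeta_j}$. Let $\phi_j\in[0,1]$ be the density of the latter measure with respect to $\pi$. We choose it as one fixed measurable function of the data involved, written in coordinates centered at $x^j$.

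The \emph{crossing} event $C_j$ occurs if \eqref{quiet} holds, the tracer stays in $x^j+\Lambda$ during $[T_j,T_j+1]$, and $u_j<\phi_j(X_{T_j+1})$. This only marks certain passages and does not alter the trajectory. On $C_j$ we write
\[
X_{T_j+1}=O_j+z_je_1,\qquad O_j=x^j+5e_1+S_j,
\]
where $z_j\in[\eta,2\eta]$ and $S_j\in[-1,1]^d$ has first coordinate $\zeta_j$. The \emph{restart data} $\Theta_j$ consist of $z_j$, the upper noise at $g_j$ seen from $O_j$, the increments of $W$ after $T_j+1$, and $(\zeta_i,u_i)_{i>j}$.

Let $\PP^*$ be the law of the same model with $h_1=20$ and $X_0=ze_1$, where $z$ is independent and uniform on $[\eta,2\eta]$. Let $\Theta$ consist of $z$, the upper noise at level $0$, $W$ and $(\zeta_i,u_i)_{i\ge1}$. Let $B$ be the event that $ze_1$ is admissible for the level $0$.

\begin{proposition}\label{prop:restart}
The following statements hold under both $\PP$ and $\PP^*$.

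(a) Let $S$ be uniform on $[-1,1]^d$ and independent of $\Theta$. For bounded measurable $F$,
\[
\E\big[\one_{C_j}F(S_j,\Theta_j)\,\big|\,\mathcal G_j\big]=c_2\,\one_{A_j}\,\E^*\big[\one_BF(S,\Theta)\big],
\]
where $c_2=c_2(\sigma)$ is bounded above and away from zero for $\sigma\in[0,1]$.

(b) On $\{T_j<\infty\}$, the events $C_i$ and the vectors $S_i$ with $i<j$ are determined by $\mathcal G_j$.

(c) On $C_j$, and until the tracer returns to height $g_j$, the path $X_{T_j+1+\cdot}-O_j$ with its crossings and their vectors $S_i$ is a function of $\Theta_j$. It is the same function that gives the path under $\PP^*$ in terms of $\Theta$.
\end{proposition}
\begin{proof}
Given $\mathcal G_j$ and $T_j<\infty$, the remaining noise, the later increments of $W$, and $(\zeta_i,u_i)_{i\ge j}$ are independent and have their original laws. Integrate first over $u_j$ and the noise that generates $v^0_{h_j,g_j}$. By construction, this replaces the law of $X_{T_j+1}$ by $c_1$ times Lebesgue measure on the admissible points. For each fixed value of $S_j$, the upper noise seen from $O_j$ has the law of the upper noise at level $0$. This gives (a), with $c_2=2^{d-1}\eta\,c_1\PP(\sigma\sup_{t\le1}|W_t|\le\varepsilon)$.

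Given $x^i$, the definitions of $A_i$ and $C_i$ involve only the noise at heights between $h_i-11$ and $g_i+11$. A path that stays in $x^i+\Lambda$ meets neither the level $g_{i-1}$ nor the level $h_{i+1}$. Since $h_{i+1}-g_i=20$, statements (b) and (c) follow.
\end{proof}

\section{Residual diffusivity for every nonzero mean}

\subsection{Records forced by the mean flux}
\noindent
We need many attempts, and a positive chance of never returning after a crossing. Both come from the following variant of the maximal ergodic lemma.

\begin{lemma}\label{lem:flux}
There is $\sigma_0>0$ such that, for $0\le\sigma\le\sigma_0$ and all $t\ge0$,
\[
\PP\Big(b_1(0)\ge\frac U4,\ \inf_{s\ge0}Z_s>-\eta\Big)\ge c_0,\qquad
\PP\Big(b_1(X_t)\ge\frac U4,\ \sup_{s\le t}Z_s<Z_t+\eta\Big)\ge c_0 .
\]
\end{lemma}
\begin{proof}
The second bound follows from the first by the time reversal in Lemma \ref{lem:stat}.

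Let $m_T=\min_{[0,T]}Z$ and $0<\tau<T$. By stationarity of increments, $\min_{[\tau,T+\tau]}Z-m_T$ has mean $U\tau$. This variable is nonpositive if $m_T<m_\tau$, and otherwise it is at most $Z_\tau-m_\tau$. Letting $T\to\infty$, we obtain
\[
U\tau\le\E[Z_\tau-m_\tau;\,F],\qquad F=\Big\{\inf_{s\ge0}Z_s=m_\tau\Big\}.
\]
Now $Z_\tau-m_\tau\le\int_0^\tau b_1(X_s)^+\,ds+2\sigma\sup_{s\le\tau}|W_s|$. Hence
\[
U\le\E[b_1(0)^+;F]+\sup_{s\le\tau}\E|b_1(X_s)-b_1(0)|+C\sigma\tau^{-1/2}.
\]
For $\tau\le1$ we have $\E\sup_{s\le\tau}|X_s|\le C\sqrt\tau$, and $b_1(X_s)$ has a fixed Gaussian law. So we can choose $\tau$, independent of $\sigma\le1$, such that the middle term is at most $U/8$ and $\PP(m_\tau\le-\eta)\le c_0$. Then choose $\sigma_0$ so that the last term is at most $U/8$.

It follows that $\E[b_1(0);F,\,b_1(0)\ge U/4]\ge U/2$. By the Cauchy--Schwarz inequality, $\PP(F,\,b_1(0)\ge U/4)\ge2c_0$. Removing the event $\{m_\tau\le-\eta\}$ gives the claim.
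\end{proof}

We decrease $\sigma_0$ so that also $\PP(\sigma_0\sup_{t\le1}|W_t|\le\eta)\ge1/2$. Under $\PP^*$, define the survival event
\[
\mathcal S=B\cap\{Z_t>0\text{ for all }t\ge0\}.
\]

\begin{lemma}\label{lem:attempts}
For $0\le\sigma\le\sigma_0$ and $t\ge2$,
\[
\PP^*(\mathcal S)\ge c_0/2,\qquad \sum_j\PP(A_j,\ T_j\le t-1)\ge ct .
\]
\end{lemma}
\begin{proof}
The first bound follows from Lemma \ref{lem:flux} and \eqref{M}, after translating the starting point to the origin.

For an integer $k\ge0$, consider the event that all of the following hold:
\begin{itemize}
\item $b_1(X_k)\ge U/4$, $\ \sup_{s\le k}Z_s<Z_k+\eta$, and $\|v\|_{C^3(X_k+2K)}\le M$;
\item some level $h_j$ lies in $(Z_k+\eta,Z_k+2\eta)$, and $\|v^-_{h_j}\|_{C^3(X_k+2K)}\le M$;
\item $\sigma|W_{k+s}-W_k|\le\eta$ for $s\le1$.
\end{itemize}
Under the first condition, the interval in the second lies in $(0,\infty)$. It contains at most one level, and the levels are independent of $(\omega,W)$. Integrating over the position of the level and using Lemmas \ref{lem:stat} and \ref{lem:flux} with \eqref{M}, we find that the event has probability at least $\frac12\cdot\frac\eta{25}\cdot\frac{c_0}2$.

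On this event, (P) shows that during $[k,k+t_0]$ the tracer stays within $\delta_0$ of $X_k$, where $b_1\ge U/8$. It gains height at least $Ut_0/8-\eta>2\eta$. So $T_j\in(k,k+1)$ and $A_j$ occurs. Different values of $k$ give different values of $j$. Summing over $0\le k\le t-2$ proves the second bound.
\end{proof}

\subsection{A lower bound on the effective diffusivity}

\begin{theorem}\label{thm:lower}
Under Assumption \ref{ass}, for every $U>0$ there are $c,\sigma_0>0$ such that
\[
\operatorname{Var}(n\cdot X_t)\ge2ct
\]
for all unit vectors $n\in\R^d$, all $t\ge2$ and all $\sigma\in[0,\sigma_0]$. In particular, $D^E(\sigma)\ge cI$ for $0<\sigma\le\sigma_0$.
\end{theorem}
\begin{proof}
Define
\[
R_j=C_j\cap\{T_j+1\le t\}\cap\{Z_s>g_j\text{ for }T_j+1\le s\le t\},\qquad
V=\sum_j\one_{R_j}\,n\cdot S_j .
\]
Each crossing takes unit time, so at most $t$ of the events $R_j$ occur.

On $C_j$, the event $R_j$ is determined by $T_j$ and $\Theta_j$. We claim that, on $R_j$, the variables $X_t-S_j$ and $\one_{R_i}S_i$ with $i\ne j$ are determined by $\mathcal G_j$ and $\Theta_j$. For $X_t-S_j$ and for $i>j$, this is Proposition \ref{prop:restart}(c). For $i<j$ it follows from part (b), because on $R_j$ the height is at least $h_j-1>g_i$ throughout $[T_j,t]$.

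Now apply part (a). Since $\E(n\cdot S)=0$ and $\E(n\cdot S)^2=1/3$, we obtain
\[
\E V=0,\qquad \E V^2=\E[V\,n\cdot X_t]=\frac13\sum_j\PP(R_j).
\]
The Cauchy--Schwarz inequality and part (a) give
\[
\operatorname{Var}(n\cdot X_t)\ge\frac13\sum_j\PP(R_j)\ge\frac{c_2}3\,\PP^*(\mathcal S)\sum_j\PP(A_j,\ T_j\le t-1).
\]
Lemma \ref{lem:attempts} completes the proof.
\end{proof}

\begin{remark}\label{rem:2d}
The theorem fails for $d=2$. In that case $v=(\partial_2\psi,-\partial_1\psi)$ with $\psi=\Psi_{12}$, and
\[
d\big(UY_t+\psi(X_t)\big)=\sigma\big(Ue_2+\nabla\psi(X_t)\big)\cdot dW_t+\tfrac12\sigma^2\Delta\psi(X_t)\,dt .
\]
The proof of Lemma \ref{lem:mart} bounds the integral of the last term by $C\sigma\sqrt t$ in $L^2$. Hence $\E Y_t^2\le C(1+\sigma^2t)$, and $D^\perp(\sigma)\le C\sigma^2$.
\end{remark}

\section{Convergence analysis as the molecular diffusion vanishes}
\noindent
In this section $U$ is large but fixed. Since $v$ is unbounded, the flow still has regions of backflow, and the tracer may stay in them for a very long time. We therefore estimate the distances between regenerations, and avoid estimating their durations. We write $O(L^{-\infty})$ for a quantity bounded by $C_pL^{-p}$ for every $p$.

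\subsection{Uniform estimates for the regeneration structure}

\begin{lemma}\label{lem:geom}
There is $U_0$, depending only on the law of $v$, with the following property. Let $U\ge U_0$, and let $M$ be large enough. Then there is $\sigma_1\in(0,\sigma_0]$ such that the following statements hold outside an event of probability $O(L^{-\infty})$, under $\PP$ or $\PP^*$, uniformly in $\sigma\in[0,\sigma_1]$. Here $\lambda=\lfloor\sqrt L\rfloor$.
\begin{itemize}
\item[(i)] $|X_t|\le12L$ whenever $Z_t\le2L$.
\item[(ii)] If the tracer reaches height $L$, it stays above $L/2$ afterwards.
\item[(iii)] If the tracer reaches height $L$, there are at least $\lambda/120$ attempts at levels in $[0,L]$ that are more than $\lambda+6$ apart from one another.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\delta=10^{-4}$, $U\ge10$ and $L$ be large. We condition on the levels and on $X_0$.

\emph{Step 1: three likely events.} Tile $\R^d$ by closed cubes of diameter $1$, called cells. A cell $Q$ is \emph{good} if $|v|\le U/10$ within distance $4$ of $Q$, and $\|v^-_{h_j}\|_{C^3(Q+K)}\le M$ for any level $h_j$ that meets $Q$. Otherwise it is \emph{bad}. If $x^j$ lies in a good cell, then $A_j$ occurs. The states of the cells have a fixed finite range of dependence. The probability that a cell is bad is at most a number $p_*$ that tends to zero as $U,M\to\infty$.

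Call two cells adjacent if their distance is at most $10$. At most $C^n$ connected sets of $n$ cells contain a given cell. Such a set has $k$ or more bad cells with probability at most $2^np_*^{k/C}$. Here $C$ depends only on $d$. Choose $U_0$ and $M$ so that $p_*$ is small enough. Then, outside an event of probability $CL^de^{-\lambda}$,
\begin{equation}\label{animal}
\text{every connected set of $n$ cells meeting $B(0,12L)$ has at most $\delta(n+\lambda)$ bad cells.}
\end{equation}

Call a time interval $[s,u]$ \emph{noisy} if $u-s\le1$ and $\sigma|W_u-W_s|>1/10$. Let $N_k$ be the largest number of non-overlapping noisy intervals in $[k,k+2]$. It is at most the number of successive displacements of size $1/20$ that $\sigma W$ makes in this period. So $\PP(N_k\ge m)\le(Ce^{-c/\sigma^2})^m$. Treating even and odd $k$ separately, we get
\[
\E\exp\sum_{k\le L/\sigma^2}N_k\le\exp\big(CL\sigma^{-2}e^{-c/\sigma^2}\big).
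\]
For small $\sigma_1$, it follows that outside an event of probability $e^{-\delta L/2}$,
\begin{equation}\label{noisy}
[0,L/\sigma^2]\text{ contains at most $\delta L$ non-overlapping noisy intervals.}
\end{equation}
Finally, apply Lemma \ref{lem:mart} at the times $2^kL/\sigma^2$. Outside an event of probability $O(L^{-\infty})$,
\begin{equation}\label{late}
Z_t>2L\quad\text{for all }t\ge L/\sigma^2 .
\end{equation}
For $\sigma=0$ we read $L/\sigma^2=\infty$, and \eqref{noisy} and \eqref{late} are trivial. From now on we assume \eqref{animal}--\eqref{late}.

\emph{Step 2: erasing loops.} For $s<t$ we construct a chain of cells. Let $Q_1$ contain $X_s$. Given $Q_i$, follow the path from its last visit to $Q_i$ before time $t$ until it has moved a distance $4$. We call this piece a step, and let $Q_{i+1}$ be a cell containing its endpoint. We stop if time $t$ comes first. The cells are distinct and form a connected set. Let $n$ be their number, and let $m$ be the number of bad cells plus the number of steps that contain a noisy interval.

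Consider a completed step that starts in a good cell and contains no noisy interval. It lasts less than one unit of time, and it gains height at least $0.9\cdot3.9/1.1-0.1>3$. The displacement between consecutive steps is at most $1$. Therefore
\begin{equation}\label{chain}
|X_t-X_s|\le5n,\qquad Z_t-Z_s\ge2n-7(m+1).
\end{equation}
Suppose that $|X_s|\le12L$ and $Z_t\le2L$. Then $t\le L/\sigma^2$ and $m\le\delta(n+2L)$, so
\[
Z_t-Z_s\ge\tfrac15|X_t-X_s|-\tfrac1{10}L .
\]
Taking $s=0$ gives (i). Taking for $s$ the first time at height $L$ gives (ii).

\emph{Step 3: counting attempts.} Suppose that the tracer reaches height $L$. From the levels $h_j\in[0,L]$, form at least $L/(30\lambda)$ disjoint groups of $\lambda+1$ consecutive levels. Each group has a period, from the first to the last of its times $T_j$, and these periods are disjoint. By \eqref{noisy}, at least half of the periods contain at most $60\delta\lambda$ non-overlapping noisy intervals. We claim that each such group contains an attempt. Taking one attempt from every second such group then gives (iii).

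Suppose that such a group has no attempt. For consecutive levels in it, take the chain from $T_j$ to $T_{j+1}$, with its numbers $n_j$ and $m_j$. Its first cell is bad, so $m_j\ge1$. Its gain in height is at most $26$, so \eqref{chain} gives $n_j\le20m_j$.

Consecutive chains are within distance $10$ of each other. Choose a shortest sequence of these chains that leads from the first to the last and in which neighbors are within distance $10$. By minimality, each cell belongs to at most two of the chosen chains. Their union is connected and spans a height of at least $24(\lambda-1)$, so it has $n\ge\lambda$ cells. Summing over the chosen chains and using \eqref{animal}, we find
\[
n\le20\sum m_j\le20\big(2\delta(n+\lambda)+60\delta\lambda\big)\le1280\,\delta n<n .
\]
This contradiction proves the claim.
\end{proof}

We keep $U$, $M$ and $\sigma_1$ as in Lemma \ref{lem:geom}. Call $j$ a \emph{regeneration} if $C_j$ occurs and $Z_t>g_j$ for all $t\ge T_j+1$. Let $\tau_1<\tau_2<\cdots$ be the times $T_j+1$ of the regenerations, with $\tau_1=\infty$ if there is none. Let $P_1,P_2,\dots$ be the corresponding points $O_j$. Put
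\[
\Delta_k=\tau_{k+1}-\tau_k,\qquad (H_k,\xi_k)=P_{k+1}-P_k\in\R\times\R^{d-1},
\]
\[
\rho_0=\sup_{t<\tau_1}|X_t|,\qquad \rho_k=\sup_{\tau_k\le t\le\tau_{k+1}}|X_t-P_k|\quad(k\ge1).
\]
Let $\mathcal E_\sigma$ be the event that the trajectory is unbounded.

\begin{lemma}\label{lem:renew}
Let $\sigma\in[0,\sigma_1]$. Almost surely there are infinitely many regenerations on $\mathcal E_\sigma$ and none on its complement. Given $\mathcal E_\sigma$, the triples $(\Delta_k,H_k,\xi_k)$ are independent and identically distributed, and the $\rho_k$ with $k\ge1$ are identically distributed. All moments of $\rho_0$, and all conditional moments of $\rho_1$, $H_1$ and $\xi_1$, are bounded uniformly in $\sigma$.
\end{lemma}
\begin{proof}
We first show that $\sup Z=\infty$ on $\mathcal S$, $\PP^*$-almost surely. For $\sigma>0$ this follows from \eqref{late}. Let $\sigma=0$. If $\sup Z<\infty$, the orbit is bounded by Lemma \ref{lem:geom}(i). By Poincar\'e's recurrence theorem and stationarity, a bounded forward orbit is almost surely recurrent. Its closure then contains the backward orbit. On $B$, property (P) shows that the backward orbit crosses the level $0$ transversally. So the forward orbit also goes below this level, and $\mathcal S$ fails.

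Next we bound the height of the first regeneration. Select attempts in order, each time taking the first one whose level exceeds the previously selected level by more than $\lambda+6$. Say that a selected attempt $j$ passes if $C_j$ occurs and the tracer then reaches $g_j+\lambda$ before returning to $g_j$. By Proposition \ref{prop:restart}, this has conditional probability at least $c_2\PP^*(\mathcal S)\ge c$ given $\mathcal G_j$. The outcome is known at the time of the next selected attempt. Hence the probability that the first $\lfloor\lambda/120\rfloor$ selected attempts exist and all fail is $O(L^{-\infty})$.

By Proposition \ref{prop:restart} and Lemma \ref{lem:geom}(ii) at scale $\lambda$, the probability that a given $j$ passes and is not a regeneration is $O(L^{-\infty})$. There are at most $L$ levels in $[0,L]$. With Lemma \ref{lem:geom}(iii), we conclude that
\[
\PP(\text{the tracer reaches height $L$, and no regeneration has $h_j\le L$})=O(L^{-\infty}).
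\]
Outside this event, the height before $\tau_1$ is at most $L+7$. So Lemma \ref{lem:geom}(i) gives $\PP(\rho_0>12L)=O(L^{-\infty})$. The same argument works under $\PP^*$. By Lemma \ref{lem:attempts}, the bound also holds under $\hat\PP=\PP^*(\,\cdot\mid\mathcal S)$. In particular, $\{\tau_1<\infty\}$ agrees almost surely with $\mathcal E_\sigma$, and it has $\hat\PP$-probability one.

Finally, the event that $j$ is the first regeneration is the intersection of three events. They are an event of $\mathcal G_j$, the event $C_j$, and the event that the restarted path survives. By Proposition \ref{prop:restart}, on this intersection $\Theta_j$ is independent of $\mathcal G_j$ and $S_j$, and it has the law of $\Theta$ under $\hat\PP$. The same holds if we start from $\hat\PP$, because, when $j$ is a regeneration, $\mathcal S$ is decided by $\mathcal G_j$. Induction completes the proof.
\end{proof}

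\subsection{Convergence of the transverse effective diffusivity}

\begin{theorem}\label{thm:limit}
Under Assumption \ref{ass}, let $U\ge U_0$. Then the limit $D^\perp(\sigma)$ in \eqref{DE} exists and is finite and positive definite for every $\sigma\in[0,\sigma_1]$, and
\[
\lim_{\sigma\to0}D^\perp(\sigma)=D^\perp(0).
\]
For $\sigma=0$, the streamline is unbounded with probability $p_0>0$. Conditionally on this event, $X_t/t\to(U/p_0)e_1$ almost surely, and $(\epsilon Y_{t/\epsilon^2})_{t\ge0}$ converges in law, as $\epsilon\to0$, to a Brownian motion with covariance matrix $2D^\perp(0)/p_0$.
\end{theorem}
\begin{proof}
\emph{Step 1: fixed $\sigma$.} Let $p_\sigma=\PP(\mathcal E_\sigma)$, which equals $1$ for $\sigma>0$. Let $(\Delta,H,\xi)$ have the common law of the increments. By Lemma \ref{lem:renew} and the law of large numbers,
\[
\frac{X_t}t\to\one_{\mathcal E_\sigma}\frac{(\E H,\E\xi)}{\E\Delta}\quad\text{almost surely},
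\]
where the limit is $0$ if $\E\Delta=\infty$. By Lemma \ref{lem:stat}, $X_t/t$ has mean $Ue_1$ and is bounded in $L^2$ for $t\ge1$. Hence
\begin{equation}\label{kac}
p_\sigma>0,\qquad \E\Delta=p_\sigma\,\E H/U<\infty,\qquad \E\xi=0 .
\end{equation}

Given $\mathcal E_\sigma$, Donsker's theorem and the convergence $\tau_k/k\to\E\Delta$ give the invariance principle for $Y$, with covariance $\E[\xi\otimes\xi]/\E\Delta$. The oscillations $\rho_k$ are negligible by their moment bounds. Since $\Delta_k\ge1$, at most $t$ regenerations occur before time $t$. Doob's inequality therefore gives $\E|Y_t|^4\le Ct^2$ for $t\ge1$. Off $\mathcal E_\sigma$ we have $|Y_t|\le\rho_0$. So the second moments converge, and \eqref{kac} yields
\begin{equation}\label{formula}
D^\perp(\sigma)=\frac U2\,\Gamma_\sigma,\qquad \Gamma_\sigma=\frac{\E\,\xi\otimes\xi}{\E H}.
\end{equation}
This matrix is bounded uniformly in $\sigma$, and it is positive definite by Theorem \ref{thm:lower}.

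\emph{Step 2: a uniform approximation.} We realize the solutions $X^\sigma$ for all $\sigma$ with the same $\omega$ and $W$. Let $T^\sigma(L)$ be the first time at height $L$, and let $Y^\sigma(L)$ be the transverse position at that time. We claim that, uniformly in $\sigma\in[0,\sigma_1]$,
\begin{equation}\label{uniform}
\E\big[Y^\sigma(L)\otimes Y^\sigma(L);\,\mathcal E_0\big]=p_0L\,\Gamma_\sigma+O(L^{5/6}).
\end{equation}

Let $G$ be the event that $X^0$ reaches height $L^{1/4}$. It contains $\mathcal E_0$ up to a null set. The moment bounds on $\rho_0$ at $\sigma=0$ give $\PP(G\setminus\mathcal E_0)=O(L^{-\infty})$.

Discard the regenerations of $X^\sigma$ with $h_j\le L^{1/4}$. There are at most $L^{1/4}$ of them, so the displacement up to the first retained one is $O(L^{1/4})$ in every $L^p$. If $h_j>L^{1/4}$, the event $G$ is determined by $\mathcal G_j$. By the last paragraph of the proof of Lemma \ref{lem:renew}, the retained increments are therefore independent, with the law of $(\Delta,H,\xi)$, conditionally on $G\cap\mathcal E_\sigma$.

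At most $L$ of these increments are completed before $T^\sigma(L)$. By the moment bounds on $H$, their number differs from $L/\E H$ by at most $L^{3/5}$, outside an event of probability $O(L^{-\infty})$. Doob's inequality and the moment bounds on $\rho_k$ now give two estimates on $G\cap\mathcal E_\sigma$. First, the fourth moment of $Y^\sigma(L)$ is $O(L^2)$. Second, $Y^\sigma(L)$ differs from the sum of the first $\lfloor L/\E H\rfloor$ retained $\xi_k$ by $O(L^{1/3})$ in $L^2$. Consequently
\[
\E\big[Y^\sigma(L)\otimes Y^\sigma(L);\,G\cap\mathcal E_\sigma\big]=\PP(G\cap\mathcal E_\sigma)\,L\,\Gamma_\sigma+O(L^{5/6}).
\]
The event $G\cap\mathcal E_\sigma$ contains $\mathcal E_0$ and exceeds it by probability $O(L^{-\infty})$. This proves \eqref{uniform}.

\emph{Step 3: the limit $\sigma\to0$.} Almost surely $X^\sigma\to X^0$ locally uniformly. The monotone function $T^0$ is almost surely continuous at $L$ on $\mathcal E_0$, for all $L$ outside a countable set. For such $L$ we have $T^\sigma(L)\to T^0(L)$ and $Y^\sigma(L)\to Y^0(L)$ almost surely on $\mathcal E_0$. By the fourth moment bound, the left side of \eqref{uniform} is continuous at $\sigma=0$. Hence
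\[
\limsup_{\sigma\to0}|\Gamma_\sigma-\Gamma_0|\le CL^{-1/6}.
\]
Letting $L\to\infty$ and using \eqref{formula} completes the proof.
\end{proof}

The last result shows that the theorem cannot be extended to the direction of the mean flow.

\begin{proposition}\label{prop:long}
If $d=3$ and $U\ge U_0$, then $p_0<1$ and $D^E_{11}(\sigma)\to\infty$ as $\sigma\to0$.
\end{proposition}
\begin{proof}
Take a smooth divergence-free field with a solid torus foliated by invariant tori of varying rotation number, such as an axisymmetric vortex ring with swirl. By Moser's twist theorem \cite{Moser}, every divergence-free field close enough to it in $C^k$ on a large ball, with $k$ large, has an invariant solid torus.

The field $b$ is this close with positive probability. Indeed, suppose a compactly supported distribution $\mu$ annihilates $\varphi*\dv F$ for all antisymmetric $F\in C_c^\infty$. Then $\check\varphi*\operatorname{curl}\mu=0$, so $\operatorname{curl}\mu=0$, and $\mu$ annihilates every smooth divergence-free field on $\R^3$. By the Hahn--Banach theorem, all such fields lie in the $C^k$ closure of the Cameron--Martin space on the ball. So bounded streamlines fill a positive volume with positive probability, and stationarity gives $p_0<1$.

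For $\sigma>0$, the variables $H_k-U\Delta_k$ are centered by \eqref{kac}. By Lemma \ref{lem:mart}, the sums of the first $n$ of them, divided by $\sqrt n$, are tight. So they have finite variance. The central limit theorem and Lemma \ref{lem:mart} give
\[
D^E_{11}(\sigma)=\frac{U\,\E(H-U\Delta)^2}{2\,\E H}.
\]
Suppose this stays bounded along a sequence $\sigma\to0$. Then so does $\E\Delta^2$. By Doob's inequality and Lemma \ref{lem:renew}, the variables
\[
L^{-1/2}\big[U\big(T^\sigma(2L)-T^\sigma(L)\big)-L\big]
\]
are bounded in probability as $L\to\infty$, uniformly along the sequence. Step 3 above transfers this to $\sigma=0$ on $\mathcal E_0$, for $L$ outside a countable set. But on $\mathcal E_0$ we have $T^0(L)/L\to p_0/U$, so the bracket is asymptotic to $(p_0-1)L$. This is a contradiction.
\end{proof}

\section{Conclusion}
\noindent
We have shown that smooth steady Gaussian flows of the form \eqref{field} in dimension $d\ge3$ have residual diffusivity as soon as their mean is nonzero. For a sufficiently strong mean, the transverse residual diffusivity is finite and equals the diffusivity of the streamlines. In three dimensions this holds even though a positive fraction of the fluid is trapped forever.

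Two questions remain open. The first is whether the transverse limit is finite for every $U>0$. Our proof uses the size of $U$ only in Lemma \ref{lem:geom}, so it would suffice to extend that lemma. The second is the case $U=0$, where the flux argument of Lemma \ref{lem:flux} gives no information.

\end{document}
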